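\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\newcommand{\prob}[1]{{\small\sc #1}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calT}{\mathcal{T}}

\begin{document}
\title{The Locality of $\Delta$-Approximation for Covering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A covering problem with at most $\Delta$ variables per constraint has a greedy $\Delta$-approximation algorithm. This paper shows that the distance over which such an algorithm must gather information grows with $\Delta$. For $3\le\Delta\le \log n/\log\log n$, every randomized distributed algorithm with polylogarithmic approximation ratio needs $\Omega(\sqrt{\Delta\log n/\log\log n})$ rounds, even for unweighted, fractional {\sc Set Cover}. This improves the 2004 bound of Kuhn, Moscibroda and Wattenhofer by a factor of $\sqrt\Delta$. The same bound holds for maximal matching in hypergraphs of rank $\Delta$. When each processor may store many variables and constraints, the paper gives a tight answer: on networks of degree $D$, ratio $\alpha$ takes $\Theta(\Delta\log D/\log\alpha)$ rounds, for every $\alpha$ between $\Delta^2\log D$ and a small power of $D$.
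\end{abstract}

\section{Introduction and summary}

How much of a covering problem must one see to set a single variable well? Does the answer depend on the number of variables in a constraint? Koufogiannakis and Young \cite{KY13} gave a greedy $\Delta$-approximation algorithm for covering with arbitrary monotone constraints of at most $\Delta$ variables each, and listed the role of locality among the questions behind their work. Their distributed implementations take $O(\log n)$ rounds for \prob{Vertex Cover} ($\Delta=2$) and $O(\log^2 n)$ rounds in general \cite{KY11}. As far as we know, the best lower bound for ratio $\Delta$ has remained the $\Omega(\sqrt{\log n/\log\log n})$ bound for \prob{Vertex Cover} \cite{KMW}, which does not grow with $\Delta$. We prove a bound that does.

\smallskip
Logarithms are base 2, and $[Q]$ denotes $\{1,\ldots,Q\}$.

\begin{definition}[\bf hosted Set Cover]
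A \prob{Set Cover} instance has {\em variables} $u$ with costs $c_u\ge0$, and {\em constraints} $e$, each a non-empty set of at most $\Delta$ variables. A vector $x\ge 0$ is {\em feasible} if $\sum_{u\in e}x_u\ge1$ for every $e$. The minimum of $c\cdot x$ over feasible $0/1$ vectors is $\opt$.

The instance is {\em hosted} on a graph of processors if every variable and every constraint is stored at one processor, and the processor of each constraint is equal or adjacent to the processor of each of its variables. The maximum degree of the graph is denoted $D$.

In the {\em standard} hosting, the graph is the variable--constraint incidence graph, each processor stores one item, and $n$ is the number of items.
\end{definition}

Computation is in the LOCAL model. Processors, variables and constraints have identifiers. Rounds are synchronous, and neither messages nor local computation are restricted. Processors may know $n$, $D$ and $\Delta$, and may share random bits. Each processor outputs the values of its own variables. After $t$ rounds, this output is a function of the random bits and of the inputs of the processors within distance $t$.

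For the lower bounds, call an algorithm {\em $\alpha$-approximate} if, with probability at least $1/2$, it outputs a feasible, possibly fractional, $x$ with $c\cdot x\le\alpha\,\opt$.

\paragraph{A lower bound that grows with $\Delta$ (Sections~\ref{sec:lower} and~\ref{sec:consequences}).}
The main result is the following.

\begin{theorem}[\bf standard hosting]\label{thm:main}
Let $\Delta\ge3$ and $\alpha\ge1$, and suppose that $\Lambda=\log n/\log(\alpha\log n)$ exceeds a suitable absolute constant. There is an unweighted \prob{Set Cover} instance with at most $n$ items and at most $\Delta$ variables per constraint on which, under the standard hosting, every $\alpha$-approximate algorithm needs
\[
\Omega\big(\min\{\sqrt{\Delta\Lambda},\ \Lambda\}\big)
\]
rounds.
\end{theorem}

For example, take $\Delta=\log^\gamma n$ with $0<\gamma<1$. Then $\Delta$-approximation needs $\log^{(1+\gamma)/2-o(1)}n$ rounds, where the previous exponent was $1/2$. Read as a bound on the ratio, the theorem says that $t\ge\Delta$ rounds give ratio no better than $n^{\Omega(\Delta/t^2)}/\log n$. The exponent in \cite{KMW} is $\Omega(1/t^2)$.

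\begin{corollary}[\bf maximal matching and independent set]\label{cor:mis}
For $3\le\Delta\le\log n/\log\log n$, each of the following needs $\Omega(\sqrt{\Delta\log n/\log\log n})$ rounds, even with success probability $1/2$:
\begin{itemize}
\item[(a)] finding a maximal matching in a hypergraph of rank $\Delta$ with at most $n$ vertices and edges;
\item[(b)] finding a maximal independent set in a graph with at most $n$ vertices and no induced $K_{1,\Delta+1}$.
\end{itemize}
\end{corollary}

\paragraph{A tight bound for general hostings (Sections~\ref{sec:greedy} and~\ref{sec:consequences}).}
An agent often controls a whole block of a program, not just one row or column. It is then natural to ask for a number of rounds that depends on the network but not on the size of the blocks. In this setting the dependence on $\Delta$ is exactly linear.

\begin{theorem}[\bf general hosting]\label{thm:hosted}
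There is a constant $C$ such that, whenever $\Delta\ge3$ and $\Delta^2\log D\le\alpha\le D^{1/C}$, the number of rounds needed to $\alpha$-approximate \prob{Set Cover} hosted on networks of degree at most $D$ is
\[
\Theta(\Delta\log D/\log\alpha).
\]
The upper bound is deterministic and gives $0/1$ solutions to weighted instances. The lower bound holds for randomized algorithms, fractional solutions and unweighted instances.
\end{theorem}

The algorithm also achieves ratio $(1+\eps)\Delta$ in $O(\Delta\,\eps^{-1}\log(D/\eps))$ rounds. At the price of a factor 4, it handles arbitrary monotone constraints over finite domains with separable cost.

\begin{figure}[t]
\centerline{\small
\begin{tabular}{|lll|}\hline
problem & rounds & where\\ \hline
\prob{Set Cover}, polylog ratio, any $\Delta\ge2$ & $\Omega(\sqrt{\log n/\log\log n})$ & \cite{KMW}\\
fractional \prob{Set Cover}, ratio $O(1)$ & $O(\log n)$ & \cite{KMW}\\
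maximal matching, any rank $\Delta\ge2$ & $\Omega(\sqrt{\log n})$;\ \ $O(\log n)$ & \cite{KS25};\ \cite{ABI,Luby}\\
maximal independent set, all graphs & $\Omega(\log n/\log\log n)$ & \cite{KS26}\\ \hline\hline
\prob{Set Cover}, polylog ratio & $\Omega(\sqrt{\Delta\log n/\log\log n})$ & Thm.~\ref{thm:main}\\
maximal matching, rank $\Delta$ & $\Omega(\sqrt{\Delta\log n/\log\log n})$ & Cor.~\ref{cor:mis}\\
hosted \prob{Set Cover}, ratio $\alpha$ & $\Theta(\Delta\log D/\log\alpha)$ & Thm.~\ref{thm:hosted}\\ \hline
\end{tabular}}
\caption{Randomized round complexity. The two new bounds in terms of $n$ assume $3\le\Delta\le\log n/\log\log n$.}
\end{figure}

\paragraph{Related work: lower bounds.}
The closest work is that of Kuhn, Moscibroda and Wattenhofer \cite{KMW}. We borrow two ideas from it. One is to hide a difference in degree by adding a small number of vertices of geometrically larger degree. The other is to remove short cycles by a lift (see also \cite{CL}). What is new here is a way to run $\Delta-2$ such hiding schemes one after another, so that their delays add while the degree of the network grows only by a factor $\mathrm{poly}(\Delta)$ for each round of delay in a single scheme.

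Khoury and Schild proved by round elimination that maximal matching in graphs needs $\Omega(\sqrt{\log n})$ rounds \cite{KS25}, and recently that maximal independent set needs $\Omega(\log n/\log\log n)$ rounds \cite{KS26}. Corollary~\ref{cor:mis}(a) exceeds the first bound once $\Delta=\omega(\log\log n)$. At its largest $\Delta$, Corollary~\ref{cor:mis}(b) gives another proof of the second bound, which is due to them. Balliu et al.\ \cite{BBKO} give rank-dependent bounds for hypergraph matching, but for randomized algorithms these are $O(\log\log n)$. Bounds of $\Omega(\log n)$ are known for {\em integer} covering with ratio close to 1 \cite{ChangLi}, and for \prob{Dominating Set} with ratio below the greedy threshold \cite{FHY}. Those results do not address fractional solutions or large ratios.

\paragraph{Related work: algorithms.}
Papadimitriou and Yannakakis \cite{PY} introduced the study of positive linear programs under local information. Fractional covering can be approximated within $n^{O(1/t)}$ in $t$ rounds \cite{KMW}. So Theorem~\ref{thm:main} is tight for fractional solutions when $\alpha\ge\log n$ and $\Delta\ge\Lambda$. Distributed algorithms that raise dual variables until primal variables become tight appear in \cite{KVY,KMW,BCS,BEKS}. Our algorithm is of this kind, with a centralized greedy algorithm run inside each processor. Davies-Peck \cite{DP} treats the case $\Delta=2$ using graph decompositions.

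\paragraph{What is left open.}
For constant $\Delta$, and in particular for \prob{Vertex Cover}, we do not improve on \cite{KMW}. Under the standard hosting we do not know whether Theorem~\ref{thm:main} is tight for $\Delta=o(\Lambda)$.

\paragraph{Organization.}
Section~\ref{sec:greedy} gives the algorithm. Section~\ref{sec:lower}, which can be read on its own, builds and analyzes the hard instance. Section~\ref{sec:consequences} chooses its parameters and derives the results above.

\section{Greedy Algorithm for Hosted Covering}\label{sec:greedy}

The algorithm maintains a dual value $y_e\ge0$ for each constraint. For a variable $u$ and a processor $p$, let $\load(u,p)$ be the sum of $y_e$ over the constraints $e\ni u$ stored at $p$. A constraint is {\em covered} once one of its variables has been bought.

\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
{\bf Greedy algorithm with budgets} (parameter $K>1$)\hfill{\small\sc Alg.\,1}

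\smallskip
Start with $y=0$ and buy every variable of cost 0. Then repeat the following.
\begin{enumerate}\itemsep0pt
\item Each processor $p$ gives each variable $u$ of its constraints the budget
\[b(u,p)=\max\{(K-1)c_u/(D+1),\ K\cdot\load(u,p)\}.\]
\item It then takes its uncovered constraints $e$ one at a time, and raises $y_e$ just until some $u\in e$ is {\em tight} at $p$, meaning $\load(u,p)=b(u,p)$.
\item Each variable $u$ with $\sum_p\load(u,p)\ge c_u$ is bought, and the neighbors are told.
\end{enumerate}
\end{minipage}}

\medskip\noindent
Step 2 is the algorithm of Bar-Yehuda and Even \cite{BYE}, with budgets in place of costs. An iteration takes two rounds.

\begin{lemma}[\bf correctness of Alg.~1]\label{lem:alg}
Let $I=1+\lceil\max\{0,\log_K\frac{D+1}{K-1}\}\rceil$. After $\Delta I$ iterations all constraints are covered, at cost at most $(2K-1)\Delta\,\opt$.
\end{lemma}
\begin{proof}
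If $u$ is tight at $p$ in $i$ different iterations, then $\load(u,p)\ge K^{i-1}(K-1)c_u/(D+1)$. For $i=I$ this is at least $c_u$, so $u$ is bought. In every iteration that begins with $e$ uncovered, one of the at most $\Delta$ variables of $e$ is tight at the processor of $e$. So $e$ is covered within $\Delta I$ iterations.

At most $D+1$ processors store constraints containing $u$. In an iteration that begins with $u$ not bought, the budgets of $u$ therefore sum to at most $(K-1)c_u+Kc_u$. Once $u$ is bought its load stops growing. Hence $y/(2K-1)$ is dual feasible, and $\sum_e y_e\le(2K-1)\opt$. A bought variable has $c_u\le\sum_{e\ni u}y_e$, so the total cost is at most $\Delta\sum_e y_e$.
\end{proof}

Taking $K=1+\eps/2$ gives the $(1+\eps)\Delta$-approximation mentioned in the introduction. The extension to arbitrary constraints is a coarsened form of the reduction to \prob{Set Cover} in \cite{KY13}. The coarsening keeps $\Delta$ unchanged.

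\begin{observation}[\bf arbitrary constraints]\label{obs:arbitrary}
Consider a feasible covering problem in which each $x_j$ has a finite domain, the cost is $\sum_j c_j(x_j)$ with each $c_j$ non-negative and non-decreasing, and each constraint is closed upwards and depends on at most $\Delta$ variables. It reduces in $O(1)$ rounds to \prob{Set Cover} with the same $\Delta$ and the same network, losing a factor of at most $4$.
\end{observation}
The proof is in the Appendix.

\section{The Hard Instance}\label{sec:lower}

This section proves the following theorem.

\begin{theorem}[\bf hard instance]\label{thm:hard}
Let $m\ge1$, $k\ge2$ and $q\ge2$ be integers. Put $T=mk$, $G=qT$ and $Q=24G^2$. There are a number $N>0$ and an unweighted hosted instance such that:
\begin{itemize}
\item[(a)] each constraint has $m+2$ variables, the network has degree at most $Q^{k+1}$, and there are $Q^{O(mk^2)}$ processors and items;
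\item[(b)] $\opt\le3N/q$;
\item[(c)] for each $\eps\in(0,1)$, under random identifiers, an algorithm with at most $2T-1$ rounds outputs a feasible fractional solution of cost at most $\eps N/2$ with probability at most $2\eps$.
\end{itemize}
\end{theorem}

\paragraph{Intuition.}
The network is bipartite. We call its two kinds of processors {\em nodes} and {\em lines}, and identify a line with the set of its neighbors. Each node has a secret string $\beta_0\beta_1\ldots\beta_m$, of which only $\beta_0$ is visible. The node stores constraints for every guess $a$ at its string.

A guess that first goes wrong at digit $j$ is covered cheaply at a line of level $j$, where many nodes with the same prefix $\beta_0\ldots\beta_{j-1}$ share one variable. For the right guess, the corresponding variable is shared with no other right guess. The only cheap way to cover right guesses is at a final line, and this requires knowing the whole secret.

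A node finds $\beta_j$ by learning which of its level-$j$ lines are cheap. It cannot start until $\beta_{j-1}$ is known, because until then all of these lines look alike. After that, a few {\em decoy} nodes delay it for $k$ further steps. Each level adds just one variable to each constraint, so we get $mk$ steps with $m+2$ variables.

\subsection{The network}

\paragraph{Constants.}
Let $\Sigma=[Q]$. Define
\[
M_{k+1}=1,\qquad M_k=GQ+1,\qquad M_i=(Q+1)M_{i+1}\ \ (2\le i<k),\qquad M_1=QM_2 .
\]
Let $F_i=Q^{k-i}$ for $1\le i\le k$, and let $F=F_1+\cdots+F_k$. Let $z_r=M_{r+1}-M_{r+2}$ for $1\le r<k$. We use four facts:
\begin{align}
&GQ\,F_i\le M_i\le6\,GQ\,F_i\quad\text{and}\quad F_i+\cdots+F_k\le2F_i &&(1\le i\le k),\label{eq:size}\\
&M_\rho\text{ and }Q\text{ divide }M_1 &&(1\le\rho\le k+1),\label{eq:div1}\\
&QM_\rho\text{ divides }z_r &&(r+2\le\rho\le k+1),\label{eq:div2}\\
&M_\rho+z_1+\cdots+z_{\rho-2}=M_2 &&(2\le\rho\le k+1).\label{eq:tele}
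\end{align}
The upper bound on $M_i$ uses $(1+1/Q)^k<3$. Fact (\ref{eq:div2}) holds because $M_{r+1}/M_{r+2}-1$ is $Q$ or $GQ$, and $M_\rho$ divides $M_{r+2}$.

\paragraph{Types.}
A {\em type} is a pair $\theta=(\beta,s)$. Here $\beta=(\beta_0,\ldots,\beta_m)\in\Sigma^{m+1}$, and $s$ is either $\infty$ or an element of $[T]$ not divisible by $k$. If $s=\infty$, the type is a {\em survivor} and has weight $w(\theta)=G$. Otherwise it is a {\em decoy} and has weight $w(\theta)=1$. One should think of $s$ as the time at which the decoy is exposed. The types with a given string have total weight at most $G+T\le2G$. We write $\beta_{<j}$ for $(\beta_0,\ldots,\beta_{j-1})$.

\paragraph{Lines.}
Every line has a {\em class}. A line of the {\em final} class consists of $Q$ nodes of one type, and every node lies on exactly one final line. The other classes are the pairs $(j,b)$ with {\em level} $j\in[m]$ and {\em color} $b\in\Sigma$.

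Fix a class $(j,b)$ and put $o=(j-1)k$. Each line of this class has a {\em grade} $\rho\in[k+1]$, and the multiset of the types of its nodes is one of the following {\em patterns} $P(\theta,\rho)$, where $\theta=(\beta,s)$.
\begin{itemize}
\item $P(\theta,1)$ consists of $M_1$ {\em members} of type $\theta$.
\item For $\rho\ge2$, $P(\theta,\rho)$ is the union of $Q$ groups, one for each $d\in\Sigma$. Let $\beta^d$ be $\beta$ with digit $j-1$ replaced by $d$. Group $d$ has $M_\rho$ {\em members} of type $(\beta^d,s)$. For each $r=1,\ldots,\rho-2$ it also has $z_r$ {\em padding} nodes. These have exposure time $o+r$, and their strings agree with $\beta^d$ outside digit $j$. Each of the $Q$ values of digit $j$ occurs $z_r/Q$ times among them.
\end{itemize}
For $\rho\ge2$, types that differ only in digit $j-1$ give the same pattern, and we regard it as a single pattern. By (\ref{eq:tele}), every pattern has $M_1$ nodes.

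A node of type $\theta=(\beta,s)$ will be a member of exactly $f(\theta,\rho)$ lines of grade $\rho$ in the class. These numbers are as follows, with all values not listed equal to 0.
\begin{itemize}
\item If $s<o$, then $f(\theta,1)=F$.
\item If $s>o+k$, then $f(\theta,\rho)=F_\rho$ for $\rho<k$. In addition, $f(\theta,k)=1$ if $\beta_j\ne b$, and $f(\theta,k+1)=1$ if $\beta_j=b$.
\item If $s=o+r$ with $1\le r<k$, then $f(\theta,\rho)=F_\rho$ for $\rho<r$, and $f(\theta,r)=F_r+\cdots+F_k-h_r$.
\end{itemize}
Here $h_r$ is the number of lines on which a node with $s=o+r$ serves as padding:
\begin{equation}\label{eq:h}
h_r=\sum_{\theta'}\ \sum_{\rho=r+2}^{k+1}\ \frac{w(\theta')\,f(\theta',\rho)\,z_r}{Q\,M_\rho}.
\end{equation}
The outer sum is over the types $\theta'$ whose string agrees with $\beta$ outside digit $j$.

\begin{lemma}[\bf the counts are consistent]\label{lem:counts}
The number $h_r$ is well defined, does not depend on $\beta$, and satisfies $0\le h_r\le F_r$. Every term of (\ref{eq:h}) is a non-negative integer.
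\end{lemma}
\begin{proof}
Use downward induction on $r$. The right side of (\ref{eq:h}) involves $h_{r'}$ only for $r'\ge r+2$. By induction, each $f(\theta',\rho)$ in it is a non-negative integer that depends on the string of $\theta'$ only through digit $j$. The sum runs over all values of that digit, so it does not depend on $\beta$. The terms are integers by (\ref{eq:div2}).

Now bound $\sum_{\theta'}w(\theta')f(\theta',\rho)/M_\rho$ for each $\rho$. For $\rho=k+1$, only the string with digit $j$ equal to $b$ contributes, so the sum is at most $2G$. For $3\le\rho\le k$ we have $f(\theta',\rho)\le2F_\rho$, so by (\ref{eq:size}) the sum is at most $Q\cdot2G\cdot2/(GQ)=4$. The total over $\rho$ is at most $2G+4k\le4G$. By (\ref{eq:size}) again,
\[
h_r\le4G\,M_{r+1}/Q\le24G^2F_{r+1}=F_r.\qedhere
\]
\end{proof}

\paragraph{Realizing the counts.}
First build a bipartite multigraph. Take $M_1w(\theta)$ nodes of each type $\theta$, and split them into final lines. For each class $(j,b)$ and each pattern $P(\theta,\rho)$, take $M_1w(\theta)f(\theta,\rho)/M_\rho$ lines with that pattern. By (\ref{eq:div1}) these are all integers.

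For each pattern and each type in it, distribute the slots of that type evenly over the nodes of that type. A member of type $\theta$ receives $f(\theta,\rho)$ slots. A padding node receives the corresponding term of (\ref{eq:h}). By Lemma~\ref{lem:counts} and the definition of $f$, {\em every node lies on exactly $F$ lines of every class $(j,b)$.} Nodes have degree $mQF+1\le Q^{k+1}$, and lines have degree at most $M_1\le Q^{k+1}$.

Next remove short cycles. A {\em lift} of a multigraph is a graph with a map onto it that restricts, at each vertex, to a bijection of the incident edges. The following lemma is standard, and the Appendix gives a proof.

\begin{lemma}[\bf lifting]\label{lem:lift}
For $D,g\ge3$, every bipartite multigraph of degree at most $D$ has a simple lift of girth at least $g$ in which all vertices have the same number of copies, and this number is $D^{O(g)}$.
\end{lemma}

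The network is such a lift with $g=4T+2$. Copies inherit their types, classes, grades and patterns, so all of the counts above still hold. Let $N$ be the number of survivor nodes. All survivor types have equally many nodes, and there are at most $NT/G=N/q$ decoy nodes.

\subsection{The variables and constraints}

All variables have cost 1.
\begin{itemize}
\item Each node $v$ stores one variable, also called $v$.
\item Each line $\ell$ of level $j$ stores a variable $(\ell,\sigma)$ for every $\sigma\in\Sigma^j$.
\item Each final line $\ell$ stores a variable $(\ell,\sigma)$ for every $\sigma\in\Sigma^{m+1}$.
\end{itemize}
Consider a node $v$ with string $\beta$ and final line $\ell_v$. For every $a\in\Sigma^{m+1}$ with $a_0=\beta_0$, and every choice of lines $\pi_1,\ldots,\pi_m$ through $v$ such that $\pi_j$ has class $(j,a_j)$, the node stores the constraint
\[
e(v,a,\pi)=\big\{\,v,\ (\pi_1,a_{<1}),\ \ldots,\ (\pi_m,a_{<m}),\ (\ell_v,a)\,\big\}.
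\]
{\em Label} each node by its digit $\beta_0$ and each line by its class. The variables and constraints are defined from the labeled network alone. Types and grades are not part of the input.

Before the lift there are $Q^{O(k+m)}$ processors. The lift multiplies this by $Q^{O(kT)}$, and each processor stores $Q^{O(mk)}$ items. This proves part (a) of Theorem~\ref{thm:hard}.

\begin{lemma}[\bf a cheap cover]\label{lem:cover}
$\opt\le3N/q$.
\end{lemma}
\begin{proof}
Buy the variable $v$ of every decoy node. For every survivor $v$, with string $\beta$, buy $(\ell_v,\beta)$. Also buy $(\ell,\beta_{<j})$ for every level $j$ and every level-$j$ line $\ell\ni v$ of grade at most $k$.

The constraints of decoys are covered. Consider $e(v,a,\pi)$ for a survivor $v$. If $a=\beta$, it contains $(\ell_v,\beta)$. Otherwise let $j\ge1$ be the first position with $a_j\ne\beta_j$. Survivors are never padding, so $v$ is a member of $\pi_j$. The color of $\pi_j$ is not $\beta_j$, so its grade is at most $k$. Thus we bought $(\pi_j,\beta_{<j})=(\pi_j,a_{<j})$.

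The decoys cost at most $N/q$, and the final lines cost $N/Q\le N/q$. A variable bought on a line of grade $\rho$ is shared by $M_\rho$ survivors. So, by (\ref{eq:size}), the remaining cost is at most
\[
N\cdot mQ\sum_{\rho=1}^kF_\rho/M_\rho\ \le\ Nmk/G\ =\ N/q.\qedhere
\]
\end{proof}

The {\em critical} constraint of a survivor $v$ with string $\beta$ is $e(v,\beta,\pi)$, where $\pi_j$ is the unique line through $v$ of class $(j,\beta_j)$ and grade $k+1$.

\begin{observation}[\bf critical constraints]\label{obs:critical}
A variable that is not stored at a final line lies in at most one critical constraint. If $\ell$ is a final line of survivors with string $\beta$, then $(\ell,\beta)$ lies in $Q$ critical constraints. No other variable of a final line lies in any.
\end{observation}
\begin{proof}
The only survivors on a line of level $j$ and grade $k+1$ are its members. Since $M_{k+1}=1$, the members have distinct digits $\beta_{j-1}$, and hence distinct prefixes $\beta_{<j}$. The other claims are immediate.
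\end{proof}

\subsection{What a processor can see}

\begin{definition}[\bf $t$-equivalence]
For $t\ge0$, write $(\beta,s)\sim_t(\beta',s')$ if $\min(s,t+1)=\min(s',t+1)$ and $\beta_i=\beta'_i$ for all $i\le t/k$. Nodes are $t$-equivalent if their types are. The {\em $t$-profile} of a line is the multiset of the $\sim_t$-classes of its nodes.
\end{definition}

So the $\sim_t$-class of a node gives digit $j$ once $t\ge jk$, and gives $s$ once $t\ge s$. Each relation $\sim_{t+1}$ refines $\sim_t$. The next lemma is the heart of the proof.

\begin{lemma}[\bf one step at a time]\label{lem:step}
For each $t\ge0$ and each class of lines, the $\sim_{t+1}$-class of a node determines the multiset of $t$-profiles of the lines of that class through it.
\end{lemma}
\begin{proof}
This is clear for the final class. Fix a class $(j,b)$ and a node $v$ of type $\theta=(\beta,s)$. Put $o=(j-1)k$ and $\tau=t-o$. By the definition of $f$, all nodes on a line of grade $\rho\ge2$ have exposure time greater than $o$, and its members have exposure time greater than $o+\rho-1$.

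\smallskip\noindent
{\bf Case 1: $\tau<0$.}
A line of grade 1 has nodes of a single type. On a line of higher grade, the strings differ only in digits $j-1$ and $j$, and all exposure times exceed $t$. Neither digit is visible to $\sim_t$. So each of the $F$ lines through $v$ consists of $M_1$ nodes that are $t$-equivalent to $v$.

\smallskip\noindent
{\bf Case 2: $\tau\ge0$.}
Call a line {\em generic} if its grade $\rho$ is at least $\tau+2$. If a generic line exists, then $\tau\le k-1$, so $\sim_t$ sees exactly the digits $0,\ldots,j-1$. For each value of digit $j-1$, a generic line through $v$ has $z_r$ nodes with exposure time $o+r$ for $r=1,\ldots,\tau$. By (\ref{eq:tele}) it has $M_{\tau+2}$ further nodes with that digit, and all of them have exposure time greater than $t$. Every node on the line agrees with $\beta$ in digits $0,\ldots,j-2$. Thus all generic lines through $v$ have the same $t$-profile, whatever their grade, and $\beta_{<j-1}$ determines it.

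Since $v$ lies on $F$ lines in all, it remains to determine the profiles, with multiplicity, of its lines of each grade $\rho\le\tau+1$.

\begin{description}
\item[Lines of which $v$ is a member.]
There are $f(\theta,\rho)$ of these. Their pattern is $P(\theta,\rho)$, whose $t$-profile is determined by the $\sim_t$-class of $\theta$.

If $\rho<k$, then $f(\theta,\rho)$ depends only on $\min(s,o+\rho+1)$, because $h_\rho$ does not depend on $\beta$. This minimum is determined, since $o+\rho\le t+1$.

If $\rho\ge k$, then $f(\theta,\rho)$ depends only on $\beta_j$ and on whether $s>jk$. Both are determined, since $t+1\ge o+k=jk$.

\item[Lines on which $v$ is padding.]
These exist only if $s=o+r$ with $1\le r\le\rho-2$. Then $s\le t$, so $r$ is determined. Specify a type $\theta'$ in (\ref{eq:h}) by its digit $j$ and its exposure time; its other digits are those of $\beta$. The number of lines through $v$ with pattern $P(\theta',\rho)$ is the corresponding term of (\ref{eq:h}), which does not depend on $\beta$. Their $t$-profile depends on $\beta$ only through the digits $\beta_i$ with $i\le t/k$.\qedhere
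\end{description}
\end{proof}

\begin{lemma}[\bf equal views]\label{lem:views}
Let $\ell$ and $\ell'$ be final lines of survivors whose strings agree in digits $0,\ldots,m-1$. Then the labeled balls of radius $2T$ around $\ell$ and $\ell'$ are isomorphic as rooted graphs.
\end{lemma}
\begin{proof}
For a node $v$ on a line $\lambda$, let $\calT_t(v,\lambda)$ be the labeled tree of non-backtracking walks from $v$ that have length at most $2t+1$ and do not begin by moving to $\lambda$. We claim that $\calT_t(v,\lambda)$ and $\calT_t(v',\lambda')$ are isomorphic whenever $v\sim_tv'$ and the lines $\lambda,\lambda'$ have the same class and the same $t$-profile.

For $t=0$, the two nodes have the same label and the same number of remaining lines in each class. Let $t\ge1$. By Lemma~\ref{lem:step}, the lines through $v$ and through $v'$ give the same multiset of pairs (class, $(t-1)$-profile). The lines $\lambda$ and $\lambda'$ give the same pair. So the remaining lines can be matched in a way that preserves these pairs.

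Let $\mu,\mu'$ be matched lines. They have the same $(t-1)$-profile, and $v\sim_{t-1}v'$. So their other nodes can be matched in pairs $u\sim_{t-1}u'$. By induction, $\calT_{t-1}(u,\mu)$ is isomorphic to $\calT_{t-1}(u',\mu')$. Joining these isomorphisms proves the claim.

All nodes of $\ell$ and $\ell'$ are $(T-1)$-equivalent. Match them arbitrarily and apply the claim with $t=T-1$. The trees of non-backtracking walks of length at most $2T$ from $\ell$ and $\ell'$ are then isomorphic. The girth is at least $4T+2$, so these trees are the balls themselves.
\end{proof}

\subsection{Local algorithms pay for the critical constraints}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Part (a) was shown above, and part (b) is Lemma~\ref{lem:cover}. For part (c), assign identifiers by independent, uniformly random bijections, one each for the processors, the variables and the constraints. Let $x$ be the output of an algorithm with at most $2T-1$ rounds. We may assume $0\le x\le1$, as truncation preserves feasibility and does not raise the cost.

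Let $\ell$ range over the $N/Q$ final lines of survivors. If the nodes of $\ell$ have string $\beta$, define
\[
\xi_\ell=\big(x_{(\ell,\,\beta_{<m}d)}\big)_{d\in\Sigma},\qquad
X_\ell=\sum_{d\in\Sigma}\xi_\ell(d),\qquad
Y_\ell=\xi_\ell(\beta_m).
\]
Suppose $\ell$ and $\ell'$ have the same prefix $\beta_{<m}$, and let $\varphi$ be the isomorphism of Lemma~\ref{lem:views}. Extend it by $(\lambda,\sigma)\mapsto(\varphi\lambda,\sigma)$ and $e(v,a,\pi)\mapsto e(\varphi v,a,\varphi\pi)$. The result is an isomorphism between the inputs of the processors within distance $2T-1$ of $\ell$ and of $\ell'$, including the neighbors and variables that those inputs mention. The identifiers are uniformly random, so $\xi_\ell$ and $\xi_{\ell'}$ have the same distribution.

Among the lines with a given prefix, each value of $\beta_m$ is equally frequent. So the average over these lines of $E\big[Y_\ell\,\mathbf 1[X_\ell\le\eps Q]\big]$ equals the common value of $\frac1QE\big[X_\ell\,\mathbf 1[X_\ell\le\eps Q]\big]$, which is at most $\eps$. Therefore
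\[
Z=Q\sum_\ell Y_\ell\,\mathbf 1[X_\ell\le\eps Q]\qquad\text{satisfies}\qquad E[Z]\le\eps N.
\]

Now suppose $x$ is feasible. Let $A$ be the sum of the variables not stored at final lines. Add up the $N$ critical constraints and use Observation~\ref{obs:critical}. If $X_\ell>\eps Q$ then $QY_\ell\le Q<X_\ell/\eps$, so
\[
N\ \le\ A+Q\sum_\ell Y_\ell\ \le\ A+\frac1\eps\sum_\ell X_\ell+Z\ \le\ \frac{c\cdot x}{\eps}+Z.
\]
If also $c\cdot x\le\eps N/2$, then $Z\ge N/2$. By Markov's inequality this has probability at most $2\eps$.
\end{proof}

\section{Consequences for Covering, Matching, and Independent Set}\label{sec:consequences}

Take $\eps=1/8$ and $q=\lceil48\alpha\rceil$ in Theorem~\ref{thm:hard}. Then $\alpha\,\opt\le N/16=\eps N/2$, so an algorithm with at most $2T-1$ rounds achieves ratio $\alpha$ with probability at most $1/4$. The same then holds for some fixed identifiers. Thus {\em every $\alpha$-approximate algorithm needs at least $2mk$ rounds on the hosted instance.} It remains to choose $m$ and $k$.

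\begin{proof}[Proof of Theorem~\ref{thm:main}]
Items adjacent in the incidence graph are stored at equal or adjacent processors. So the hosted network can simulate a $t$-round algorithm for the standard hosting in $t+O(1)$ rounds. Let $\eta>0$ be a small constant, and take
\[
m=\min\{\Delta-2,\ \lfloor\eta\Lambda\rfloor\},\qquad k=\big\lfloor\sqrt{4\eta\Lambda/m}\,\big\rfloor .
\]
For large $\Lambda$ we have $m\ge1$ and $k\ge2$. Also $T\le mk^2\le4\eta\Lambda\le\log n$, so $\log Q=O(\log(\alpha\log n))$. The number of items is $Q^{O(mk^2)}=2^{O(\eta\log n)}$, which is at most $n$ when $\eta$ is small enough. Finally,
\[
mk\ge\sqrt{\eta m\Lambda}=\Omega\big(\min\{\sqrt{\Delta\Lambda},\Lambda\}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mis}]
Take the instance of Theorem~\ref{thm:main} with $\alpha=\Delta$, so that $\Lambda=\Theta(\log n/\log\log n)$. Its constraints are the edges of a hypergraph of rank at most $\Delta$. A matching has at most $\opt$ edges, and the variables in a maximal matching form a cover. So a maximal matching gives a $\Delta$-approximation after one more round. This proves (a).

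For (b), join two constraints if they share a variable. Every neighborhood in this graph is a union of at most $\Delta$ cliques, so there is no induced $K_{1,\Delta+1}$. Its maximal independent sets are the maximal matchings of the hypergraph. The incidence graph can simulate each of its rounds in two rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hosted}]
For the upper bound, run Alg.~1 with $K=(\alpha/\Delta+1)/2$. Since $\alpha\ge\Delta^2\ge9$, we have $K\ge(\sqrt\alpha+1)/2\ge\max\{2,\alpha^{1/4}\}$. By Lemma~\ref{lem:alg} the ratio is at most $\alpha$, and the number of rounds is $O(\Delta\log D/\log\alpha)$.

For the lower bound, take
\[
m=\Delta-2,\qquad Q_0=24(q\Delta\log D)^2,\qquad k=\lfloor\log D/\log Q_0\rfloor-1 .
\]
Since $\alpha\ge\Delta\log D$, we have $Q_0\le\alpha^{O(1)}$. If $C$ is large enough, it follows that $k\ge2$ and $k=\Omega(\log D/\log\alpha)$. Also $T\le\Delta\log D$, so $Q\le Q_0$, and the network has degree at most $Q_0^{k+1}\le D$. The number of rounds needed is at least $2mk=\Omega(\Delta\log D/\log\alpha)$.
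\end{proof}

\section*{Appendix}

\paragraph{Proof of Observation~\ref{obs:arbitrary} (arbitrary constraints).}
Subtracting a constant from each $c_j$, assume that its minimum is 0. Adding the constant back cannot worsen the ratio. The {\em thresholds} of $x_j$ are the distinct values $\max\{z : c_j(z)\le\gamma\}$, where $z$ ranges over the domain and $\gamma$ is 0 or an integer power of 2. The lowest threshold costs 0, and the highest is the maximum of the domain.

For each threshold $z$ but the lowest, create a variable $(j,z)$ of cost $c_j(z)$. Consider a constraint $S$ and an assignment $y$ of thresholds to its variables that violates $S$. Create the constraint consisting of the variables $(j,y_j^+)$, where $y_j^+$ is the next threshold above $y_j$, if there is one. This set has at most $\Delta$ elements, and it is non-empty because the problem is feasible. Store each new item with the item it came from.

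Given a cover, let $x_j$ be the highest threshold bought for $j$, or the lowest threshold if none was bought. If $x$ violated some $S$, the constraint created for $y=x$ would be uncovered. So $x$ is feasible, and it costs no more than the cover.

Conversely, given a feasible $x^*$, let $z_j$ be the least threshold that is at least $x^*_j$, and buy all variables $(j,z)$ with $z\le z_j$. The vector $(z_j)_j$ is feasible, so it exceeds each violating $y$ in some coordinate. Hence all constraints are covered. If $c_j(x^*_j)=0$, nothing is bought for $j$. Otherwise let $2^i$ be the least power of 2 that is at least $c_j(x_j^*)$. The thresholds bought for $j$ arise from distinct $\gamma\le2^i$, so they cost at most $2^{i+1}<4c_j(x_j^*)$ in total.\qed

\paragraph{Proof of Lemma~\ref{lem:lift} (lifting).}
Erd\H{o}s and Sachs \cite{ES} showed that, for $D,g\ge3$, there is a $D$-regular graph of girth at least $g$ on $D^{O(g)}$ vertices. Let $\Gamma$ be its bipartite double cover, which is also $D$-regular with girth at least $g$. Let $B$ be the given multigraph. By K\"onig's theorem, both $B$ and $\Gamma$ have proper edge colorings with $D$ colors. Write $\gamma^i$ for the neighbor of $\gamma\in V(\Gamma)$ along color $i$.

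The lift has vertex set $V(B)\times V(\Gamma)$. For each edge $uv$ of $B$ with color $i$, and each $\gamma$, it has the edge joining $(u,\gamma)$ to $(v,\gamma^i)$. Each vertex $(u,\gamma)$ meets exactly one copy of each edge at $u$, so this is a lift. Consecutive edges of a cycle in the lift have different colors; this includes a cycle formed by two parallel edges. The cycle therefore projects to a closed non-backtracking walk in $\Gamma$, and so has length at least $g$.\qed

\end{document}
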